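\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\app}[1]{\refstepcounter{section}\bigskip\begin{center}{\sc Appendix \thesection}: #1\end{center}}

\title{Optimal Estimation of Weighted Average Derivatives with an Interval Censored Outcome}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When an outcome is interval censored, the weighted average derivative of its regression function is identified up to a convex set. The support function of this set has been claimed to admit efficient estimation at the parametric rate. We show that no regular $\sqrt n$-consistent estimator exists when the censoring intervals have positive width, and we characterize the obstruction. For the density weighted derivative of the conditional mean, we then find the minimax rate, including its logarithmic factors, both for each bound and for the whole set. The result covers every dimension, every H\"older smoothness $s>1$ of the covariate density, and every margin exponent in $[0,1]$, including the case of no margin condition. We also give confidence intervals for smooth densities. As a by-product, we obtain the exact rate for estimating the $L^1$ norm of a H\"older signal in white noise.
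\end{abstract}

\section{Introduction}

Income, wealth and expenditure are often recorded only up to a bracket. The regression function of such an outcome is then known only to lie between two identified functions (Manski and Tamer, 2002), and its average slope is known only to lie in a set. This paper determines how accurately that set can be estimated.

Let $Z\in\R^\ell$ be a covariate with density $f$. We observe $Z$ together with bounds $Y_L\le Y\le Y_U$ on an outcome $Y$, whose regression function is $m$. For a weight $w\ge0$, the parameter is
\[
\theta\equiv E[w(Z)\nabla m(Z)].
\]
Kaido (2013) shows that the identified set $\Theta_0(P)$ of $\theta$ is convex and computes its support function. His Theorems 3.1 and 4.1 assert that the support function has a finite semiparametric efficiency bound, and that a kernel estimator attains the bound at rate $\sqrt n$ when $w=f$.\footnote{Numbers refer to the December 2013 preprint.} The same score is used by Semenova (2023, Example 3). To our knowledge, these are the strongest results that have been stated for the problem.

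Our first contribution is to show that these two assertions fail. The regression function that attains the support function jumps from one bound to the other where a directional derivative of $wf$ changes sign. The jump contributes a surface integral to the pathwise derivative. We give a necessary and sufficient condition for this term to be absent. The condition is violated in every direction as soon as the intervals have positive width.

Our second and main contribution is the optimal rate that replaces $\sqrt n$. We work in the setting of Kaido's estimator, mean regression with $w=f$. If $f$ has smoothness $s>1$ and the margin exponent is $\alpha\in[0,1]$, the minimax risk decays with exponent
\[
\min\Big\{\frac{s}{2s+1},\ \frac{(1+\alpha)(s-1)}{2s+\ell}\Big\}.
\]
Theorem \ref{thm:rate} gives upper and lower bounds that agree up to a constant, for all $(s,\alpha,\ell)$. It covers a single bound as well as the whole set in Hausdorff distance. The choice $\alpha=0$ imposes no margin condition, and no regularity of the switching surface is assumed. We also show that a studentized kernel estimator is asymptotically normal when $f$ is smooth.

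This paper is related to three lines of work. For point identified average derivatives, Powell, Stock and Stoker (1989) construct a $\sqrt n$-consistent estimator, and Newey and Stoker (1993) derive the efficiency bound. Yu (2014) observes that the parametric rate is lost when the density does not vanish on the boundary of its support.

Second, Chen and Gao (2025) show that $n^{-s/(2s+1)}$ is the optimal rate for integrals over hypersurfaces, given a regular level set and enough smoothness. Our first exponent has the same origin. In place of a regular level set, we use only a margin condition of the kind introduced by Mammen and Tsybakov (1999); see also Audibert and Tsybakov (2007).

Third, our second exponent comes from a nonsmooth integral functional. We use polynomial approximation and moment matching, following Lepski, Nemirovski and Spokoiny (1999), Cai and Low (2011), and Han, Jiao, Weissman and Wu (2020). For the $L^1$ norm over a H\"older ball, the first of these papers leaves a logarithmic gap. Han, Jiao and Mukherjee (2020) close it for Besov balls and leave the H\"older case open. Our matching bounds rest on a new device, in which the degree of the approximation decreases as the spatial scale becomes finer. It also settles that case (Remark \ref{rem:L1}).

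Section \ref{sec:setting} sets up the problem. Section \ref{sec:eff} treats the efficiency bound. Section \ref{sec:est} gives the minimax rates and the limit theory, and Section \ref{sec:conc} concludes. All proofs are in the appendix.

\section{General Setting}\label{sec:setting}

The data are $n$ independent draws of $X=(Y_L,Y_U,Z)\sim P$. Let $m_L\le m_U$ be the regression functions of $Y_L$ and $Y_U$, for example their conditional means or conditional quantiles. Put
\[
\Delta\equiv m_U-m_L,\qquad g\equiv wf,\qquad l\equiv-\nabla g/f .
\]
If $g$ vanishes on the boundary of the support $\mathcal Z$ of $Z$, integration by parts gives $\theta=E[m(Z)l(Z)]$. The object to be estimated is therefore
\[
\Theta_0(P)\equiv\{E[m(Z)l(Z)]:m_L\le m\le m_U\}.
\]
Let $\mathbb S^\ell$ be the unit sphere of $\R^\ell$, and write $\partial_p=p'\nabla$. By Theorem 2.1 of Kaido (2013), or by maximizing pointwise, the support function $\upsilon_P(p)\equiv\sup_{\theta\in\Theta_0(P)}p'\theta$ is
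\begin{equation}\label{eq:supp}
\upsilon_P(p)=-\int m_p\,\partial_pg\,dz,\qquad m_p\equiv m_L+\Delta\,1\{\partial_pg<0\}.
\end{equation}
For compact convex sets, the Hausdorff distance $d_H$ equals the supremum distance between support functions.

\begin{example}\label{ex:mode}
Let $\ell=1$, let every bracket have width one, and let $g$ be unimodal. The identified interval has length $\upsilon_P(1)+\upsilon_P(-1)=\int|g'|=2\max g$. Estimating this length amounts to estimating the height of a curve at its mode.
\end{example}

\section{Efficiency Bound}\label{sec:eff}

In this section, we show that the difficulty in Example \ref{ex:mode} is general. Fix $p\in\mathbb S^\ell$, and let $\mathcal O\equiv\{z:g(z)>0,\ \Delta(z)>0\}$.

\begin{assumption}\label{as:basic}
(i) $\mathcal Z$ is compact and convex, and $f$ and $w$ are bounded. (ii) $g\not\equiv0$ is continuous on $\mathcal Z$, vanishes on its boundary, and has a bounded continuous gradient in its interior. (iii) $m_L$ and $m_U$ are Lipschitz. (iv) $\partial_pg\ne0$ a.e.\ on $\mathcal O$.
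\end{assumption}

Part (iv) excludes ties, the usual source of irregularity in bounds.\footnote{Assumption 3.1(ii) of Kaido (2013) asks that the zero set of every measurable function be null, which cannot hold literally. It is used there to exclude ties, and we read it in that way.} The weight is either known, in which case we set $\kappa=1$, or equal to $f$, in which case we set $\kappa=2$.

For $\phi\in C^1(\R^\ell)$ with $E[\phi(Z)]=0$, consider the submodel $dP_\eta=(1+\eta\phi(z))\,dP$. It leaves $m_L$ and $m_U$ unchanged, and it is among the submodels used by Kaido (2013). Call $T_n$ \emph{regular} if $\sqrt n(T_n-\upsilon_{P_{\eta_n}}(p))$ has one and the same limit law under $P_{\eta_n}$, for all such $\phi$ and all $\eta_n=O(n^{-1/2})$.

\begin{theorem}\label{thm:eff}
Suppose Assumption \ref{as:basic} holds.

(a) The derivative of $\upsilon_{P_\eta}(p)$ at $\eta=0$ is $\dot\upsilon(\phi)=-\kappa\int m_p\,\partial_p(g\phi)\,dz$.

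(b) The map $\dot\upsilon$ is bounded in the $L^2(P)$ norm if and only if $g$ is monotone on every segment in $\mathcal O$ that is parallel to $p$. In that case,
\begin{equation}\label{eq:score}
\dot\upsilon(\phi)=\kappa E\big[w\,(\partial_pm_L+1\{\partial_pg<0\}\partial_p\Delta)\,\phi\big].
\end{equation}

(c) If the condition in (b) fails, there is no regular estimator of $\upsilon_P(p)$. It fails whenever $\Delta>0$ on $\{g>0\}$.
\end{theorem}

\begin{remark}
Formula \eqref{eq:score} is the part of Kaido's influence function that accounts for the unknown density. The proof of his Lemma C.9 obtains it by integrating by parts with the almost everywhere gradient of $m_p$. That step omits the jump of $m_p$. Theorem \ref{thm:eff} identifies exactly when the omission is harmless. Formula \eqref{eq:supp} is not affected.
\end{remark}

\section{Estimation in Mean Regression with the Density Weight}\label{sec:est}

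From now on $m_L$ and $m_U$ are conditional means and $w=f$, so that $l=-2\nabla f$.

\subsection{Minimax rates}

Fix $s>1$, $\alpha\in[0,1]$ and $\Lambda>0$. We write $\|f\|_{C^s}\le\Lambda$ if the derivatives of $f$ of order at most $\lceil s\rceil-1$ are bounded by $\Lambda$, and those of top order are H\"older with exponent $s-\lceil s\rceil+1$ and constant $\Lambda$. Let $\mathbf P$ be the set of distributions that satisfy the following assumption.

\begin{assumption}\label{as:class}
(i) $-1\le Y_L\le Y_U\le1$, $f$ vanishes outside the unit ball, and $\|f\|_{C^s}\le\Lambda$ on $\R^\ell$. (ii) $m_L$ and $m_U$ are $\Lambda$-Lipschitz. (iii) For all $p\in\mathbb S^\ell$ and $t>0$,
\[
E\big[(Y_U-Y_L)\,1\{|p'l(Z)|\le t\}\big]\le\Lambda t^\alpha .
\]
\end{assumption}

Part (iii) is the margin condition. It is void if $\alpha=0$ and $\Lambda\ge2$. It holds with $\alpha=1$ if the variables $p'l(Z)$ have uniformly bounded densities. When $\ell\ge2$, averaging over $p$ shows that no larger exponent is possible unless $Y_L=Y_U$ a.s.

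Define
\begin{gather*}
R_n(p)\equiv\inf_{\hat\upsilon}\sup_{P\in\mathbf P}E|\hat\upsilon-\upsilon_P(p)|,\qquad
R_n^H\equiv\inf_{\hat\Theta}\sup_{P\in\mathbf P}E\,d_H(\hat\Theta,\Theta_0(P)),\\
\beta_1\equiv\frac{s}{2s+1},\qquad\beta_2\equiv\frac{(1+\alpha)(s-1)}{2s+\ell}.
\end{gather*}
The infima run over all estimators, possibly randomized. We write $x_n\asymp y_n$ if $x_n/y_n$ stays between two positive constants for large $n$.

\begin{theorem}\label{thm:rate}
Let $\ell\ge1$, $s>1$ and $\alpha\in[0,1]$, and let $\Lambda$ exceed a constant that depends only on $(\ell,s,\alpha)$. The following hold for every $p\in\mathbb S^\ell$.

(a) If $\beta_2<\beta_1$, then
\[
R_n(p)\asymp R_n^H\asymp\Big(\frac{\log n}{n}\Big)^{\beta_2}\frac1{(\log n)^{1+\alpha}}.
\]

(b) If $\beta_2\ge\beta_1$, and we are not in case (c), then
\[
R_n(p)\asymp n^{-\beta_1},\qquad
R_n^H\asymp\begin{cases}n^{-\beta_1},&\ell=1,\\(\log n/n)^{\beta_1},&\ell\ge2.\end{cases}
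\]

(c) If $\ell=1$, $s>2$ and $\alpha=1/(s-1)$, so that $\beta_1=\beta_2$, then
\[
R_n(p)\asymp R_n^H\asymp n^{-\beta_1}(\log n)^{1-\beta_1}.
\]
\end{theorem}

The exponent $\beta_1$ is the cost of integrating $f$ over the switching surface. It does not depend on the dimension. The exponent $\beta_2$ is the cost of not knowing the sign of $\partial_pf$. For $\alpha=1$, case (b) applies exactly when $\ell\le2s-2-2/s$, which includes the smoothness assumed in Kaido's Theorem 4.1. In case (c) there can be logarithmically many detectable switching points.

The upper bounds hold for every $\Lambda$. Those for $R_n(p)$ use the margin condition only in direction $p$.

\subsection{Estimators and inference}

Let $K$ be a smooth kernel supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,\lceil s\rceil$. Put $K_b=b^{-\ell}K(\cdot/b)$ and $U_b=-2\partial_pK_b$. Take disjoint subsamples $\mathcal I_1,\dots,\mathcal I_4$ of size $N=\lfloor n/4\rfloor$. The first is used to estimate the sign of $p'l$:
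\[
\hat u(z)\equiv\frac1N\sum_{i\in\mathcal I_1}U_{\tilde h}(z-Z_i),\qquad
\hat Y_{p,i}\equiv Y_{L,i}+(Y_{U,i}-Y_{L,i})1\{\hat u(Z_i)>0\}.
\]
A split sample version of Kaido's estimator is then
\begin{equation}\label{eq:est}
\hat\upsilon_n\equiv\frac1N\sum_{j\in\mathcal I_3}\hat H_j,\qquad
\hat H_j\equiv\frac1N\sum_{i\in\mathcal I_2}\hat Y_{p,i}\,U_b(Z_i-Z_j).
\end{equation}
With $\tilde h=n^{-1/(2s+\ell)}$, it attains $R_n(p)$ in case (b) for $b=n^{-1/(2s+1)}$, and in case (c) for $b=(n\log n)^{-1/(2s+1)}$.

In case (a), we add to \eqref{eq:est} an estimate of the loss from sign errors, which uses $\mathcal I_4$. We approximate $|x|$ by a trigonometric polynomial of degree about $\log n$ and decompose $p'l$ by scale. Fine scales are noisy, but the H\"older condition makes them small. They can therefore be handled by Taylor expansions of low degree, which keeps the variance under control.

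Let $\hat\sigma_n^2$ be the sample variance of $(\hat H_j)_{j\in\mathcal I_3}$. The next theorem yields confidence intervals for each bound.

\begin{theorem}\label{thm:clt}
Let $\beta_2>\beta_1$ and $P\in\mathbf P$. Suppose there is a point at which $\partial_pf=0$, $\partial_p^2f\ne0$ and $\Delta f>0$. Take $\tilde h=n^{-1/(2s+\ell)}$ and $b=n^{-1/(2s+1)}/\log n$. Then
\[
\sqrt N\,(\hat\upsilon_n-\upsilon_P(p))/\hat\sigma_n\stackrel{L}{\to}\mathcal N(0,1),
\]
and $b\hat\sigma_n^2$ is bounded away from zero and infinity in probability.
\end{theorem}

\begin{remark}\label{rem:L1}
Suppose we observe $u(z)\,dz+n^{-1/2}dW(z)$ on $[0,1]$, where $W$ is a Brownian motion and $u$ lies in a H\"older ball of order $a>0$. The minimax absolute error for estimating $\int|u|$ is
\[
\asymp(\log n/n)^{a/(2a+1)}/\log n .
\]
This is proved in Appendix E. The rate is faster than the upper bound $(n\log n)^{-a/(2a+1)}$ of Lepski, Nemirovski and Spokoiny (1999). Han, Jiao and Mukherjee (2020) proved that bound optimal over Besov balls with finite integrability index, and expected it to be optimal over H\"older balls too.
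\end{remark}

\section{Concluding remarks}\label{sec:conc}

Interval censoring of the outcome makes the bounds on an average derivative irregular, even in the absence of ties. For the density weighted derivative of the mean, we have found the optimal rate at every smoothness level.

Several questions remain. Our estimators use the values of $(s,\alpha,\Lambda)$, and we have not studied adaptation or sharp constants. For known weights and for quantiles, Theorem \ref{thm:eff} rules out regular estimation, but we have not derived the rates. We have also not treated an interval censored covariate.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Audibert, J.-Y., and A. B. Tsybakov (2007): Fast learning rates for plug-in classifiers. \emph{Ann. Statist.} 35.

Cai, T. T., and M. G. Low (2011): Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39.

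Chen, X., and W. Y. Gao (2025): Thin sets are not equally thin: minimax learning of submanifold integrals. arXiv:2507.12673.

Han, Y., J. Jiao, and R. Mukherjee (2020): On estimation of $L_r$-norms in Gaussian white noise models. \emph{Probab. Theory Related Fields} 177.

Han, Y., J. Jiao, T. Weissman, and Y. Wu (2020): Optimal rates of entropy estimation over Lipschitz balls. \emph{Ann. Statist.} 48.

Kaido, H. (2013): Asymptotically efficient estimation of weighted average derivatives with an interval censored variable. arXiv:1312.6102. Published in \emph{Econometric Theory} 33 (2017).

Lepski, O., A. Nemirovski, and V. Spokoiny (1999): On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113.

Mammen, E., and A. B. Tsybakov (1999): Smooth discrimination analysis. \emph{Ann. Statist.} 27.

Manski, C. F., and E. Tamer (2002): Inference on regressions with interval data on a regressor or outcome. \emph{Econometrica} 70.

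Nemirovsky, A. S., and D. B. Yudin (1983): \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley.

Newey, W. K., and T. M. Stoker (1993): Efficiency of weighted average derivative estimators and index models. \emph{Econometrica} 61.

Powell, J. L., J. H. Stock, and T. M. Stoker (1989): Semiparametric estimation of index coefficients. \emph{Econometrica} 57.

Semenova, V. (2023): Debiased machine learning of set-identified linear models. \emph{J. Econometrics} 235. arXiv:1712.10024.

Tsybakov, A. B. (2009): \emph{Introduction to Nonparametric Estimation}. Springer.

van der Vaart, A. W. (1991): On differentiable functionals. \emph{Ann. Statist.} 19.

Yu, P. (2014): A note on average derivative estimation. Working paper, University of Auckland.
\par}

\clearpage
\appendix
\begin{center}{\large\sc Supplemental Appendix}\end{center}

Appendix A fixes notation, and Appendix B proves Theorem \ref{thm:eff}. Appendices C and D prove the upper and lower bounds in Theorem \ref{thm:rate}. Appendix E proves Theorem \ref{thm:clt} and Remark \ref{rem:L1}.

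\app{Notation and Definitions}

Positive constants $c$ and $C$ may change from line to line. They do not depend on $n$, and in Appendices C and D they do not depend on $P\in\mathbf P$ or $p$. We take $n$ large throughout. We write $B_r$ for the centered ball of radius $r$, $|\cdot|$ for the Lebesgue measure of a set, and $\iota_1$ for the first coordinate vector.

In the setting of Section \ref{sec:est}, put
\[
a=s-1,\quad u=-2\partial_pf,\quad\psi=1\{u>0\},\quad\omega=\Delta f,\quad\Psi=m_Lf+\omega\psi .
\]
Then $\upsilon_P(p)=\int\Psi u$, and $\omega$ is Lipschitz. Define $\hat\psi$ and $\hat\Psi$ by replacing $u$ with $\hat u$, and let $\mathcal E=\int\omega|\hat\psi-\psi|$. With $u_b=U_b*f$, Taylor's theorem gives $|K_b*f-f|\le Cb^s$ and $|u_b-u|\le Cb^a$.

The margin condition reads $\int\omega1\{|u|\le t\}\le\Lambda t^\alpha$. Summing over dyadic ranges of $|u|$ gives
\begin{equation}\label{eq:dyadic}
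\int\omega\min\{1,t/|u|\}^2\le Ct^\alpha .
\end{equation}

Finally, $\beta_2=(a+a\alpha)/(2s+\ell)$ and
\[
\frac{a+1}{2s+\ell}\le\beta_1\le\frac{a+\ell}{2s+\ell},
\]
with strict inequalities if $\ell\ge2$. Hence in case (a) we have $a\alpha<\ell$. In cases (b) and (c) we have $a\alpha\ge1$, with equality only if $\ell=1$. In those cases also $s\ge2$, and $2a/(2s+\ell)\ge\beta_1$ gives $\ell<2s-2$.

\app{Proof of Theorem \ref{thm:eff}}

(a) Under $P_\eta$, $g$ becomes $g_\eta=g(1+\eta\phi)^\kappa$. The integrand in \eqref{eq:supp} becomes $-m_L\partial_pg_\eta+\Delta(-\partial_pg_\eta)_+$, which is Lipschitz in $\eta$ uniformly in $z$. At interior zeros of $g$ we have $\partial_pg_\eta\equiv0$. By Assumption \ref{as:basic}(iv), the integrand is therefore differentiable at $\eta=0$ for a.e.\ $z$, with derivative $-\kappa m_p\partial_p(g\phi)$. Dominated convergence gives the claim.

(b) Let $\psi=1\{\partial_pg<0\}$, and suppose $\dot\upsilon$ is bounded. Adding constants, we see that the formula in (a) is bounded on all $\phi\in C^1$. Taking $\phi=\varphi/g$ with $\varphi\in C_c^\infty(\mathcal O)$ shows that the distributional derivative $\partial_pm_p$ is in $L^2_{\rm loc}(\mathcal O)$. The same then holds for $\psi=(m_p-m_L)/\Delta$.

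On almost every line parallel to $p$, the function $\psi$ thus agrees a.e.\ with a continuous function on each component of the intersection with $\mathcal O$. Being an indicator, it is a.e.\ constant there, so $g$ is monotone there. Continuity of $g$ extends this to every line.

Conversely, suppose the monotonicity condition holds. By Assumption \ref{as:basic}(iv), on almost every line $\psi$ is a.e.\ constant on each such component. The product $g\Delta$ vanishes at the endpoints of the component, and $\Delta\partial_p(g\phi)=0$ off $\mathcal O$. Integrating by parts on each component gives $\int\psi\Delta\,\partial_p(g\phi)=-\int\psi g\phi\,\partial_p\Delta$. Also $\int m_L\partial_p(g\phi)=-\int g\phi\,\partial_pm_L$. This proves \eqref{eq:score}, which is bounded.

(c) We use the standard link between regularity and differentiability (van der Vaart, 1991), for which a direct argument is short. Let $T_n$ be regular, and choose $M$ so that its limit law gives mass more than $3/4$ to $(-M,M)$. Let $E\phi=0$, $E\phi^2=1$ and $\eta_n=1/(2\sqrt n)$.

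The $\chi^2$ divergence of $P_{\eta_n}^n$ from $P^n$ is at most $e^{1/4}-1$, so their total variation distance is less than $1/2$. For large $n$, the events $\{\sqrt n|T_n-\upsilon_P(p)|<M\}$ and $\{\sqrt n|T_n-\upsilon_{P_{\eta_n}}(p)|<M\}$ must therefore intersect. Hence $|\dot\upsilon(\phi)|\le4M$, and $\dot\upsilon$ is bounded.

Finally, if $\Delta>0$ on $\{g>0\}$, then $g$ vanishes at both ends of a maximal segment in $\mathcal O$. It is not monotone on that segment. \qed

\app{Upper Bounds in Theorem \ref{thm:rate}}

The proof has three steps.

\noindent\emph{Step 1:} Lemma \ref{lem:sign} shows that the margin condition limits the oscillation of $\psi$. Lemmas \ref{lem:lin} and \ref{lem:smooth} use this to analyze $\hat\upsilon_n$.

\noindent\emph{Step 2:} Lemmas \ref{lem:exp} and \ref{lem:rough} construct the correction for case (a).

\noindent\emph{Step 3:} We pass from single directions to the whole set.

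Let $\mu(b)=b+b^{a\alpha}$, except that $\mu(b)=b\log(1/b)$ if $a\alpha=1<a$.

\begin{lemma}\label{lem:sign}
If $|y|\le b\le1/2$, then $\int|\Psi(z+yp)-\Psi(z)|\,dz\le C\mu(b)$.
\end{lemma}

\begin{proof}
Let $F$ be the set of $z\in B_1$ such that $u$ has a zero on the segment from $z-bp$ to $z+bp$. Since $m_Lf$ and $\omega$ are Lipschitz, it suffices to show that $\int_F\omega\le C\mu(b)$. If $a\le1$, then $|u|\le Cb^a$ on $F$, and the margin condition gives the result.

Let $a>1$ and $M=\lceil a\rceil$. Fix a line parallel to $p$, and identify it with $\R$. Let $\rho(z)$ be the infimum of those $r$ for which $[z-r,z+r]$ contains $M$ distinct zeros of $u$. The function $\rho$ is $1$-Lipschitz, and $\rho\le1$ because $u$ vanishes outside $B_1$. By Rolle's theorem, each of $u,u',\dots,u^{(M-1)}$ has a zero in such an interval. The H\"older condition then gives
\[
|u(z)|\le C\rho(z)^a .
\]

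For each $r\in\{4b,8b,\dots\}$ with $r\le1$, partition the line into intervals $I$ of length $r/2$. Call $I$ active if it contains a point $z\in B_1$ with $r\le\rho(z)<2r$. The $b$-neighborhood of an active interval contains fewer than $M$ zeros, so $|F\cap I|\le2Mb$. As $\omega$ is Lipschitz,
\[
\int_{F\cap I}\omega\le2Mb\max_I\omega\le Cb\Big(\frac1r\int_I\omega+|I|\Big).
\]
On an active interval, $r/2\le\rho\le5r/2$. Thus $|u|\le Cr^a$ there. Moreover, almost every point lies in at most three active intervals over all $r$, so their total length is bounded.

The points of $F$ not covered by active intervals have $\rho<4b$. On the line, therefore,
\[
\int_F\omega\le\int\omega1\{|u|\le Cb^a\}+Cb\sum_r\frac1r\int\omega1\{|u|\le Cr^a\}+Cb .
\]
Integrating over the lines that meet $B_1$ gives the bound $C(b^{a\alpha}+b\sum_rr^{a\alpha-1}+b)\le C\mu(b)$.
\end{proof}

\begin{lemma}\label{lem:lin}
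Conditionally on $\mathcal I_1$,
\[
\Big|E\hat\upsilon_n-\int\hat\Psi u\Big|\le Cb^a(\mathcal E+\mu(b)),\qquad
\Var(\hat\upsilon_n)\le C\,\frac{\mathcal E+\mu(b)}{nb^2}+\frac C{n^2b^{\ell+2}} .
\]
\end{lemma}

\begin{proof}
Let $\bar\Psi(z)=\int_0^1\Psi(z+tbp)\,dt$. By Lemma \ref{lem:sign},
\[
\|\hat\Psi-\bar\Psi\|_1\le\mathcal E+C\mu(b),\qquad\|\partial_p\bar\Psi\|_1\le C\mu(b)/b .
\]
We have $E\hat\upsilon_n=\int\hat\Psi u_b$, and integration by parts gives
\[
\int\hat\Psi(u_b-u)=\int(\hat\Psi-\bar\Psi)(u_b-u)+2\int\partial_p\bar\Psi\,(K_b*f-f).
\]
This proves the first bound.

For the second, note that $\hat\upsilon_n$ is a two-sample $U$-statistic whose kernel has second moment at most $Cb^{-\ell-2}$. One projection, $\hat Y_{p,i}u_b(Z_i)$, is bounded. The other is $\tilde H(Z_j)$, where $\tilde H(z')=\int\hat\Psi(z)U_b(z-z')\,dz$. We have $\|\tilde H\|_\infty\le C/b$. Splitting $\hat\Psi$ as above gives $\|\tilde H\|_1\le C(\mathcal E+\mu(b))/b$. Hence $E\tilde H(Z_j)^2\le C(\mathcal E+\mu(b))/b^2$, and Hoeffding's decomposition completes the proof.
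\end{proof}

\begin{lemma}\label{lem:smooth}
In cases (b) and (c), with the bandwidths stated after \eqref{eq:est}, $E|\hat\upsilon_n-\upsilon_P(p)|$ is at most a constant times the rate claimed for $R_n(p)$.
\end{lemma}

\begin{proof}
The usual fourth moment bound for independent sums gives $E|\hat u(z)-u(z)|^4\le C\tilde h^{4a}$. A sign error requires $|\hat u-u|\ge|u|$, so it has probability at most $C\min\{1,\tilde h^a/|u|\}^4$. Also $\upsilon_P(p)-\int\hat\Psi u=\int\omega|u||\hat\psi-\psi|$. By \eqref{eq:dyadic},
\begin{equation}\label{eq:pilot}
E\Big|\upsilon_P(p)-\int\hat\Psi u\Big|\le Cn^{-\beta_2},\qquad E\mathcal E\le Cn^{-\beta_2\alpha/(1+\alpha)} .
\end{equation}
Since $a\alpha\ge1$, we have $\alpha/(1+\alpha)\ge1/s$. Thus $E\mathcal E\le Cn^{-1/(2s+1)}\le C\mu(b)$. Since $\ell<2s-2$, we have $nb^{\ell+1}\ge1$. Lemma \ref{lem:lin} now bounds the risk by
\[
C\big\{b^a\mu(b)+(\mu(b)/(nb^2))^{1/2}+n^{-\beta_2}\big\}.
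\]
Here $\mu(b)\asymp b$ in case (b), and $\mu(b)\asymp b\log n$ in case (c). Substituting $b$ gives the claim.
\end{proof}

For case (a), set
\[
h=\tilde h=(\log n/n)^{1/(2s+\ell)},\qquad\epsilon=C_0h^a,\qquad k=\lfloor c_0\log n\rfloor,
\]
where $c_0\in(0,1]$ will be chosen small. By Bernstein's inequality on a grid of polynomially small mesh, we can fix $C_0$ so that the event $\mathcal A=\{\sup_{B_1}|\hat u-u|\le\epsilon\}$ has probability at least $1-1/n$.

The next lemma uses independent Poisson processes $\Pi_0,\Pi_1,\dots$ with intensities $n_jf$, where $n_j=2^{-j}n/16$. They can be drawn from $\mathcal I_4$ unless their total size exceeds $N$, which has probability at most $e^{-cn}$. We analyze the exact Poisson processes, and add this probability to the error probability at the end.

\begin{lemma}\label{lem:exp}
There is a function $v$ with $|v-u|\le C\epsilon k^{-2}$, and there are statistics $\hat v(z)$ and $\hat e(\lambda,z)$ based on the $\Pi_j$, such that for real $|\lambda|\le k/\epsilon$,
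\[
E\hat v=v,\qquad\Var(\hat v)\le\epsilon^2e^{Ck},\qquad|E\hat e-e^{i\lambda v}|\le Ck^{-2},\qquad E|\hat e|^2\le e^{Ck}.
\]
The statistics at $z$ depend only on the points within distance $h$ of $z$. The constant $C$ does not depend on $c_0$.
\end{lemma}

\begin{proof}
Let $h_j=2^{-j}h$, let $J$ be the least integer with $2^{-Ja}\le k^{-2}$, and take $v=u_{h_J}$. Put $U^{(0)}=U_h$ and $U^{(j)}=U_{h_j}-U_{h_{j-1}}$ for $j\ge1$. Fix $z$, and let
\[
d_j=(U^{(j)}*f)(z),\qquad\sigma_j^2=n_j^{-1}\big((U^{(j)})^2*f\big)(z),\qquad\Omega=k/\epsilon .
\]
Then $v(z)=\sum_{j\le J}d_j$. Using $nh^{\ell+2}=h^{-2a}\log n$ and $k\le\log n$, we obtain
\begin{equation}\label{eq:levels}
\Omega|d_j|\le Ck2^{-ja}\quad(j\ge1),\qquad\Omega^2\sigma_j^2\le Ck2^{j(\ell+3)}\quad(j\ge0).
\end{equation}
The statistic $\hat v=\sum_{j\le J}n_j^{-1}\sum_{Z\in\Pi_j}U^{(j)}(z-Z)$ has mean $v$ and variance $\sum_j\sigma_j^2\le\epsilon^2k^C$.

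For $\zeta\in\mathbb C$, define
\[
Q_j(\zeta)=\prod_{Z\in\Pi_j}\big(1+\zeta U^{(j)}(z-Z)/n_j\big).
\]
The Poisson identity $E\prod_{Z\in\Pi_j}\varphi(Z)=\exp\{n_j\int(\varphi-1)f\}$ yields
\begin{equation}\label{eq:moments}
EQ_j(\zeta)=e^{\zeta d_j},\qquad E|Q_j(\zeta)|^2=\exp\{2d_j\operatorname{Re}\zeta+|\zeta|^2\sigma_j^2\}.
\end{equation}
For $j\ge1$, let $\bar Q_j$ be the Taylor polynomial of $Q_j$ at zero of degree $k_j=\lceil C_1k2^{-ja/4}\rceil$. By \eqref{eq:levels}, we can choose $C_1$ so that $k_j\ge e^2\Omega|d_j|$ for all $P\in\mathbf P$ and all $z$. Set
\[
\hat e(\lambda,z)=Q_0(i\lambda)\prod_{j=1}^J\bar Q_j(i\lambda).
\]

The mean of $\bar Q_j(i\lambda)$ is the Taylor polynomial of $e^{i\lambda d_j}$ of degree $k_j$. Its error is at most $(\Omega|d_j|)^{k_j+1}/(k_j+1)!\le e^{-k_j}$. Since $k_j\ge c\sqrt k$ for $j\le J$, and $J\le C\log k$, independence gives $|E\hat e-e^{i\lambda v}|\le Ck^{-2}$.

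By \eqref{eq:levels} and \eqref{eq:moments}, $E|Q_0(i\lambda)|^2\le e^{Ck}$. For $j\ge1$, use the circle of radius $\rho_j=2^{-j(\ell+4)/2}\Omega$. On it, the $L^2$ norm of $Q_j$ is at most $\exp(Ck2^{-j})$. By Cauchy's formula, the coefficient of $\zeta^r$ has $L^2$ norm at most $\rho_j^{-r}\exp(Ck2^{-j})$. Summing over $r\le k_j$ gives
\[
\|\bar Q_j(i\lambda)\|_{L^2}\le2\cdot2^{jk_j(\ell+4)/2}\exp(Ck2^{-j}).
\]
Finally, $\sum_{j\le J}jk_j\le Ck+J^2\le Ck$. Multiplying these bounds gives $E|\hat e|^2\le e^{Ck}$.
\end{proof}

\begin{lemma}\label{lem:rough}
In case (a), there is an estimator whose error exceeds $C(\epsilon/k)^{1+\alpha}$ with probability at most $n^{-c}$.
\end{lemma}

\begin{proof}
Condition on $\mathcal I_1$, and assume that $\mathcal A$ occurs. Let $\mathcal W=\{z\in B_1:|\hat u(z)|\le\epsilon\}$. On $B_1\setminus\mathcal W$ we have $\hat\psi=\psi$, and on $\mathcal W$ we have $|u|\le2\epsilon$. Therefore $\mathcal E\le\int_{\mathcal W}\omega\le C\epsilon^\alpha$, and
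\begin{equation}\label{eq:split}
\upsilon_P(p)=\int\hat\Psi u+\int_{\mathcal W}\omega\,\big\{\tfrac12|u|+(\tfrac12-\hat\psi)u\big\}.
\end{equation}

\emph{The first term.} Use $\hat\upsilon_n$ with $b=n^{-\delta}b_0$, where $b_0=\min\{h,h^{a(1+\alpha)/s}\}$ and $\delta>0$ is small. We have $\mathcal E+\mu(b)\le C(b+\epsilon^\alpha)\log n$. By Lemma \ref{lem:lin}, the bias is at most $Cn^{-a\delta}\epsilon^{1+\alpha}\log n$.

We claim that the variance is at most $n^{-c}\epsilon^{2+2\alpha}$ if $\delta$ is small enough. It suffices to check this for $b=b_0$.

If $a\alpha\le1$, then $b_0=h\le C\epsilon^\alpha$ and $(nh^{\ell+2})^{-1}\le C\epsilon^2$. The variance bound is at most $C\epsilon^{2+\alpha}h^\ell\log n$, which suffices because $a\alpha<\ell$.

If $a\alpha>1$, then $b_0=(\log n/n)^{\beta_2/s}$, $b_0^s\asymp\epsilon^{1+\alpha}$ and $\epsilon^\alpha\le Cb_0$. The variance bound divided by $b_0^{2s}$ is at most
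\[
\frac{C\log n}{nb_0^{2s+1}}+\frac C{n^2b_0^{2s+\ell+2}} .
\]
The first ratio is polynomially small because $\beta_2<\beta_1$. The second is polynomially small because
\[
\frac{\beta_2(2s+\ell+2)}s\le\frac{2(s-1)(2s+\ell+2)}{s(2s+\ell)}<2 .
\]

\emph{The second term.} Let $\Phi$ be the convolution of the $2\pi$-periodic extension of $|x|$ with the Jackson kernel. This kernel is the probability density on $[-\pi,\pi]$ proportional to $(\sin(ky/2)/\sin(y/2))^4$, and it is at most $Ck(1+k|y|)^{-4}$. Then $\Phi$ is $1$-Lipschitz, and $\Phi(x)=\sum_{|\nu|\le2k}c_\nu e^{i\nu x}$ with $\sum|c_\nu|\le\pi$.

For $|x|\le1$, the symmetric second difference of the periodic function at $x$ with step $y$ vanishes if $|y|\le|x|$. It is at most $2|y|$ in modulus otherwise. Hence
\begin{equation}\label{eq:jackson}
\big|\Phi(x)-|x|\big|\le Ck^{-1}(1+k|x|)^{-2},\qquad|x|\le1 .
\end{equation}
Define
\begin{align*}
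\hat G(z)&=\epsilon\operatorname{Re}\sum_\nu c_\nu\,\hat e\Big(\frac\nu{2\epsilon},z\Big)+\big(\tfrac12-\hat\psi(z)\big)\hat v(z),\\
\hat T&=\frac1N\sum_{i\in\mathcal I_2}(Y_{U,i}-Y_{L,i})\,1_{\mathcal W}(Z_i)\,\hat G(Z_i).
\end{align*}
By Lemma \ref{lem:exp}, on $\mathcal W$ we have
\[
E\hat G=\epsilon\,\Phi(u/(2\epsilon))+(\tfrac12-\hat\psi)u+O(\epsilon k^{-2}),\qquad E\hat G^2\le\epsilon^2e^{Ck}.
\]
By \eqref{eq:jackson} and \eqref{eq:dyadic}, $E\hat T=\int_{\mathcal W}\omega E\hat G$ differs from the second term of \eqref{eq:split} by at most
\[
C(\epsilon/k)^{1+\alpha}+C\epsilon^{1+\alpha}k^{-2}\le C(\epsilon/k)^{1+\alpha}.
\]

Given the Poisson processes, $\hat T$ has mean $\int_{\mathcal W}\omega\hat G$ and variance at most $Cn^{-1}\int_{\mathcal W}\omega\hat G^2$. Values of $\hat G$ at points more than $2h$ apart are independent. Therefore
\[
\Var(\hat T)\le C(n^{-1}+h^\ell)\,\epsilon^{2+\alpha}e^{Ck}.
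\]
Since $a\alpha<\ell$, this is at most $n^{-c}\epsilon^{2+2\alpha}$ when $c_0$ is small. Chebyshev's inequality shows that $\hat\upsilon_n+\hat T$ has the required property.
\end{proof}

\begin{proof}[Proof of the upper bounds]
Every $\Theta_0(P)$ lies in a fixed ball $B_R$. Truncating the estimator of Lemma \ref{lem:rough} and boosting its confidence, as below, will give $R_n(p)$ in case (a). Lemma \ref{lem:smooth} gives $R_n(p)$ in the other cases. If $\ell=1$, we estimate the two endpoints separately, which gives $R_n^H$ as well.

We use the median device of Nemirovsky and Yudin (1983). Suppose $M$ independent estimates each miss the target by more than $r$ with probability at most $q$. Then their median does so with probability at most $2^Mq^{M/2}$.

In case (a), split the sample into a large fixed number of blocks and apply Lemma \ref{lem:rough}. In case (b) with $\ell\ge2$, use $\lceil C\log n\rceil$ blocks and apply Lemma \ref{lem:smooth} with Markov's inequality. Either way we obtain estimators $\tilde\upsilon(p)$ with
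\[
\Pr\big(|\tilde\upsilon(p)-\upsilon_P(p)|>r_n\big)\le n^{-\ell},
\]
where $r_n$ is a constant times the rate claimed for $R_n^H$. Truncation to $[-R,R]$ now gives the bound on $R_n(p)$ in case (a).

Let $\mathcal D$ be a $1/n$-net of $\mathbb S^\ell$ with at most $Cn^{\ell-1}$ points. Set
\[
\hat\Theta_n=\{\theta\in B_R:p'\theta\le\tilde\upsilon(p)+r_n\text{ for all }p\in\mathcal D\},
\]
and replace it by $\{0\}$ if it is empty. With probability at least $1-C/n$, this set contains $\Theta_0(P)$, and its support function exceeds $\upsilon_P$ by at most $2r_n+2R/n$. Hence $E\,d_H(\hat\Theta_n,\Theta_0(P))\le Cr_n$.
\end{proof}

\app{Lower Bounds in Theorem \ref{thm:rate}}

Since $R_n^H\ge R_n(p)$, and the constructions can be rotated, we bound $R_n(p)$ for $p=\iota_1$. Throughout, $Y_L=0$ and $Y_U=\Delta(Z)$. Here $\Delta$ is a fixed smooth function with values in $[0,1]$, equal to one on $B_{1/8}$ and to zero outside $B_{1/4}$. Only $f$ varies, and
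\[
\upsilon_f(p)=\int\Delta\,(-\partial_p(f^2))_+\,dz .
\]
If $\Lambda$ is large, the model belongs to $\mathbf P$ provided that $f$ is supported in $B_1$, $\|f\|_{C^s}\le C$, and
\begin{equation}\label{eq:leb}
|\{z\in B_{1/4}:|\partial_qf(z)|\le t\}|\le Ct^\alpha\qquad\text{for all }q\in\mathbb S^\ell,\ t>0 .
\end{equation}
Let $\chi_0\ge0$ be smooth, equal to one on $B_{1/2}$, and supported in $B_{3/4}$.

We first treat cases (b) and (c) by testing arguments. Lemmas \ref{lem:prior}--\ref{lem:tv} then treat case (a).

\begin{proof}[Proof of the lower bounds in cases (b) and (c)]
We use two standard facts (Tsybakov, 2009, Theorems 2.2 and 2.5). The minimax risk is at least $cd$ if two hypotheses at distance $d$ have bounded Kullback--Leibler divergence. The same holds if $M+1\ge3$ hypotheses are pairwise at distance at least $d$, and each has divergence at most $\frac1{10}\log M$ from the first.

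If $f_1=f_0$ outside $B_{1/8}$, then
\begin{equation}\label{eq:convex}
\upsilon_{f_1}(p)-\upsilon_{f_0}(p)\ge-\int_{\{\partial_pf_0<0\}}\partial_p(f_1^2-f_0^2),
\end{equation}
with equality if $\partial_pf_1$ and $\partial_pf_0$ have the same sign. Fix $\varrho\in C_c^\infty(-1,1)$ with $\int\varrho=0$ and $\varrho(0)=1$.

\emph{Case (b).} Let $f_0\propto\chi_0(z)(1-|z|^2)$ and
\[
\varphi(z)=\delta b^s\varrho(z_1/b)\,\chi_1(z_2,\dots,z_\ell).
\]
Here $\chi_1\ge0$ is a nonzero smooth function supported in $\{z_2\ge1/32\}\cap B_{1/16}$, and $\chi_1=1$ if $\ell=1$. Since $s\ge2$, the density $f_1=f_0+\varphi$ is strongly concave on $B_{1/2}$ for small $\delta$. Thus $\partial_qf_1$ decreases at a rate bounded away from zero along lines parallel to $q$, and \eqref{eq:leb} holds with exponent one. The same is true of $f_0$.

For $p=\iota_1$, the right side of \eqref{eq:convex} is $\int_{\{z_1=0\}}(f_1^2-f_0^2)\ge c\delta b^s$. The divergence between the sample laws is at most $C\delta^2nb^{2s+1}$. Taking $b=n^{-1/(2s+1)}$ gives $R_n(p)\ge cn^{-\beta_1}$.

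For $\ell\ge2$, take instead $b=(\log n/n)^{1/(2s+1)}$. Let $f_j$ and $p_j$ be obtained by rotating $\varphi$ and $\iota_1$ in the $(z_1,z_2)$ plane through the angles $128jb\in(0,1]$. There are $M\asymp1/b$ of them.

If $i\ne j$, then $|p_i'z|\ge b$ on the support of $f_j-f_0$. Also $|\nabla\varphi|\le C\delta b$. For small $\delta$, the functions $\partial_{p_i}f_j$ and $\partial_{p_i}f_0$ therefore have the same sign. By \eqref{eq:convex},
\[
\upsilon_{f_j}(p_i)=\upsilon_{f_0}(p_i)\le\upsilon_{f_i}(p_i)-c\delta b^s .
\]
The identified sets are thus pairwise $c\delta b^s$ apart, and the divergences are at most $C\delta^2\log n$. For small $\delta$ we obtain $R_n^H\ge c(\log n/n)^{\beta_1}$.

\emph{Case (c).} Let $f_0\propto\chi_0(z)(1+|z|^s\cos\log|z|)$, which is in $C^s$. On $B_{1/2}$, the derivative $f_0'$ is a constant times $\operatorname{sgn}(z)|z|^a\cos(\log|z|+\vartheta_0)$ for some $\vartheta_0$. Take $b=(n\log n)^{-1/(2s+1)}$. There are $M\asymp\log n$ local maxima $z_j$ in $[\sqrt b,1/16]$. Put
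\[
f_1=f_0+b^s\sum_j\varrho((z-z_j)/b).
\]
On a dyadic shell $|z|\asymp r$, the perturbation changes $f_0'$ by $o(r^a)$ and $f_0''$ by $o(r^{a-1})$, since $a>1$. For $f\in\{f_0,f_1\}$, the part of the shell where $|f'|\le cr^a$ is therefore covered by boundedly many intervals on which $|f''|\ge cr^{a-1}$. The left side of \eqref{eq:leb} is then at most
\[
C\sum_r\min\{r,tr^{1-a}\}\le Ct^{1/a}=Ct^\alpha .
\]
By \eqref{eq:convex}, the two values of $\upsilon(1)$ differ by at least $cMb^s$. The divergence is at most $CnMb^{2s+1}\le C$. Since $Mb^s\asymp n^{-\beta_1}(\log n)^{1-\beta_1}$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:prior}
For each $k\ge3$, there are a $C^2$ function $S$ supported in $[-1,1]$ and probability densities $\pi_\pm$ on $[-1,1]$ with the following properties. The constants $c_*>0$ and $C$ do not depend on $k$.

(i) $\pi_+-\pi_-=2c_*S''$, and $\pi_\pm$ have the same moments up to order $k$.

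(ii) $\int_I\pi_\pm\le C|I|^\alpha$ for every interval $I$.

(iii) $S(0)=k^{-1-\alpha}$ and $|S(x)|\le k^{-1-\alpha}\min\{1,(kx)^{-2}\}$.
\end{lemma}

\begin{proof}
Let $F_k(\vartheta)=(\sin k\vartheta/(k\sin\vartheta))^2$, a trigonometric polynomial of degree $2k-2$. For $|\vartheta|\le\pi/2$, define
\[
S(\sin\vartheta)=k^{-1-\alpha}\cos^5\vartheta\,\cos(4k\vartheta)\,F_k(\vartheta).
\]
Then (iii) is clear. Substituting $x=\sin\vartheta$ shows that $\int x^jS\,dx=0$ for $j<2k-4$. Indeed, for odd $j$ this follows by parity. For even $j$, the function $\sin^j\vartheta\cos^6\vartheta\,F_k(\vartheta)$ has period $\pi$ and degree less than $4k$. It follows that $\int x^jS''\,dx=0$ for $j\le k$.

For $i\le2$, we have $|F_k^{(i)}(\vartheta)|\le Ck^i(1+k|\vartheta|)^{-2}$. This follows from Bernstein's inequality for trigonometric polynomials when $k|\vartheta|\le1$, and by differentiation otherwise. The factor $\cos^5\vartheta$ absorbs the singularities of the change of variable at $x=\pm1$. Hence
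\[
|S''(x)|\le Ck^{1-\alpha}(1+k|x|)^{-2},\qquad\int_I|S''|\le C\min\{k^{-\alpha},k^{1-\alpha}|I|\}\le C|I|^\alpha .
\]
Choose $c_*$ so that $c_*\int|S''|\le1$ for all $k$. Let $\pi_\pm=c_*|S''|\pm c_*S''+c'$ on $[-1,1]$, where $c'\in[0,1/2]$ makes the integrals equal to one.
\end{proof}

We now construct random densities for case (a). Recall that $a\alpha<\ell$, and fix $\eta>0$ with $a\alpha(1+\eta)<\ell$. Put
\begin{gather*}
h=(\log n/n)^{1/(2s+\ell)},\qquad k=\lceil C_2\log n\rceil,\qquad r_0=h^{a\alpha/\ell}/16,\\
b_j=h^{(1+\eta)^j},\qquad\epsilon_j=2^{-j}b_j^a\qquad(j\ge0),
\end{gather*}
where $C_2$ will be chosen large. Let $f_0=c_n\chi_0(z)\{1-(|z|-r_0)_+^s\}$, where $c_n\asymp1$ is the normalizing constant. This density is constant on $B_{r_0}$. Derivatives of order $i$ of $(|z|-r_0)_+^s$ are at most $C(|z|-r_0)^{s-i}$ outside $B_{r_0}$, so $\|f_0\|_{C^s}\le C$.

Let $\chi$ be smooth and even, equal to one on $[-\frac12,\frac12]^\ell$, and supported in $(-\frac34,\frac34)^\ell$. Put $\phi_\nu(y)=y_\nu\chi(y)$, and define
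\begin{equation}\label{eq:random}
f=f_0+\sum_{j\ge0}2^{-j}b_j^s\sum_{i\in\mathbb Z^\ell:\,|b_ji|\le3/8}\ \sum_{\nu=1}^\ell\xi_{j,i,\nu}\,\phi_\nu(z/b_j-i).
\end{equation}
For any coefficients in $[-1,1]$, this is a density with $\|f\|_{C^s}\le C$, and $f\ge c$ on $B_{1/2}$. The terms of level $j$ have gradient at most $C\epsilon_j$ in total.

Let $\mathcal J=\{i\in2\mathbb Z^\ell:|hi|\le r_0/2\}$, so that $\#\mathcal J\asymp h^{a\alpha-\ell}$. Call the coefficients $\xi_i=\xi_{0,i,1}$ with $i\in\mathcal J$ \emph{special}, and all others \emph{ordinary}. The special bumps have disjoint supports inside $B_{r_0}$.

Under the prior $\mathbb P_\pm$, all coefficients are independent. Special ones have density $\pi_\pm$, and ordinary ones have a fixed smooth density $\pi_0$ supported in $[-1,1]$. The ordinary coefficients serve only to enforce the margin condition at all thresholds and in all directions.

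\begin{lemma}\label{lem:margin}
Under each prior, \eqref{eq:leb} holds with probability tending to one.
\end{lemma}

\begin{proof}
Let $\mathcal F_j$ be generated by the coefficients of levels at most $j$, with $\mathcal F_{-1}$ trivial. Define
\[
G_j(q,t)=t^{-\alpha}\int_{B_{1/4}}\mathbb P_\pm\big(|\partial_qf(z)|\le t\mid\mathcal F_j\big)\,dz,\qquad
G_j^*=\sup_{q\in\mathbb S^\ell,\,0<t\le1}G_j(q,t).
\]
Given $z\in B_{1/4}$ and $j$, choose $i$ with $z/b_j-i\in[-\frac12,\frac12]^\ell$. Then $\xi_{j,i,\nu}$ enters $\partial_qf(z)$ with coefficient $\epsilon_jq_\nu$, and $|q_\nu|\ge\ell^{-1/2}$ for some $\nu$. By Lemma \ref{lem:prior}(ii) and the boundedness of $\pi_0$,
\begin{equation}\label{eq:small}
\mathbb P_\pm\big(|\partial_qf(z)|\le t\mid\mathcal F_{j-1}\big)\le C(t/\epsilon_j)^\alpha .
\end{equation}

\emph{The initial bound.} For $2r_0\le|z|\le1/4$, we have $|\partial_qf_0(z)|\ge c|z|^{a-1}|q'z|$. On a sphere of radius $\rho$ in this range, the fraction of points with $|\partial_qf_0|\le t$ is therefore at most $C(t\rho^{-a})^\alpha$. For $t\ge\epsilon_0$, this gives
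\[
|\{z\in B_{1/4}:|\partial_qf_0|\le t\}|\le Cr_0^\ell+Ct^\alpha\int_0^1\rho^{\ell-1-a\alpha}\,d\rho\le Ct^\alpha .
\]
The event $|\partial_qf(z)|\le t$ requires $|\partial_qf_0(z)|\le C\max\{t,\epsilon_0\}$. Combining this with \eqref{eq:small} for $j=0$ gives $G_{-1}^*\le C$.

\emph{One level.} Fix $j\ge0$ and $(q,t)$, and condition on $\mathcal F_{j-1}$. Split the integral that defines $G_j$ over the cubes $b_j(i+[-\frac12,\frac12]^\ell)$. The terms are nonnegative, and their sum has conditional mean $G_{j-1}(q,t)$. By \eqref{eq:small} and the choice of $\eta$, each is at most $Cb_j^\ell\epsilon_{j+1}^{-\alpha}\le b_j^{3\gamma}$ for a fixed $\gamma>0$. Terms whose indices agree modulo $3$ are conditionally independent.

If $V$ is a sum of independent variables in $[0,x^3]$, with $x\le1$, then $E\exp\{x^{-2}(V-EV)\}\le\exp(EV/x)$. Hence $\Pr(V>(1+x)EV+x)\le e^{-1/x}$. Apply this to each of the $3^\ell$ classes with $x=b_j^\gamma$. We obtain
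\begin{equation}\label{eq:step}
G_j(q,t)\le(1+b_j^\gamma)\,G_{j-1}(q,t)+3^\ell b_j^\gamma,
\end{equation}
except with probability $3^\ell\exp(-b_j^{-\gamma})$.

\emph{Uniformity.} Given $\mathcal F_j$, the variable $\partial_qf(z)$ has a density $\rho_{z,q}(x)$. It is a mixture of translates of $\pi_0$ rescaled by $\epsilon_{j+1}q_\nu$, where $\nu$ can be chosen locally in $q$ so that $|q_\nu|\ge c$. The translation is Lipschitz in $q$ with a bounded constant. Thus $\rho_{z,q}(x)$ is bounded and Lipschitz in $(q,x)$, with constants at most $C\epsilon_{j+1}^{-2}$. Now
\[
G_j(q,t)=t^{1-\alpha}\int_{B_{1/4}}\int_{-1}^1\rho_{z,q}(tx)\,dx\,dz .
\]
So $G_j$ is H\"older in $(q,t)$, with a fixed positive exponent and constant $C\epsilon_{j+1}^{-2}$. A deterministic grid of $b_j^{-C}$ points therefore determines $G_j^*$ to within $b_j^\gamma$.

Take a union bound in \eqref{eq:step} over these grids and over $j$. With probability tending to one, $G_j^*\le(1+b_j^\gamma)G_{j-1}^*+Cb_j^\gamma$ for all $j$, and so $\sup_jG_j^*\le C$.

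Finally, let $t\le1/2$. Choose $j$ so large that the levels beyond $j$ have gradient at most $t/2$. At every $z$ with $|\partial_qf(z)|\le t$, the conditional probability that appears in $G_j(q,2t)$ equals one. The left side of \eqref{eq:leb} is thus at most $(2t)^\alpha G_j^*$. Larger $t$ are trivial.
\end{proof}

Let $\upsilon^0$ be the value of $\upsilon_f(\iota_1)$ when all special coefficients are set to zero. It is a function of the ordinary coefficients.

\begin{lemma}\label{lem:sep}
There are numbers $t_\pm$ with $t_+-t_-\ge c(h^a/k)^{1+\alpha}$ such that, under $\mathbb P_\pm$,
\[
\upsilon_f(\iota_1)-\upsilon^0=t_\pm+o_p(t_+-t_-).
\]
\end{lemma}

\begin{proof}
On the support of the special bump $i$, write $z=h(i+y)$. There
\[
f=c_n+O(h^s),\qquad\partial_1f=\epsilon_0\{\xi_iA(y)+V_i(y)\}+O(\epsilon_1).
\]
Here $A=\partial_1\phi_1$, and $V_i$ collects the ordinary terms of level zero. The law of $V_i$ does not depend on $i$ or $n$. It follows that
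\begin{gather*}
\upsilon_f(\iota_1)-\upsilon^0=2c_n\epsilon_0h^\ell\sum_{i\in\mathcal J}\{T_i+O(h^c)\},\\
T_i=\int\{(-\xi_iA-V_i)_+-(-V_i)_+\}\,dy .
\end{gather*}
Integrating by parts twice in $\xi_i$ gives
\[
E_+T_i-E_-T_i=2c_*\int_{\{A\ne0\}}|A(y)|\,E\,S\big(-V_i(y)/A(y)\big)\,dy .
\]
By Lemma \ref{lem:prior}(iii), $k^{1+\alpha}S(x)$ converges boundedly to $1\{x=0\}$. On $(-\frac14,\frac14)^\ell$ we have $A=1$ and $V_i=0$. By dominated convergence, $k^{1+\alpha}(E_+T_i-E_-T_i)$ has a positive limit.

Set $t_\pm=2c_n\epsilon_0h^\ell\,\#\mathcal J\,E_\pm T_i$. Since $h^\ell\,\#\mathcal J\asymp h^{a\alpha}$, these numbers have the stated separation. The $T_i$ are bounded, and each is correlated with boundedly many others. Their average therefore has standard deviation $O((\#\mathcal J)^{-1/2})$. This and the $O(h^c)$ remainder are both $o(k^{-1-\alpha})$.
\end{proof}

\begin{lemma}\label{lem:tv}
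If $C_2$ is large, the joint laws of the sample and the ordinary coefficients under $\mathbb P_+$ and $\mathbb P_-$ have total variation distance tending to zero.
\end{lemma}

\begin{proof}
Change the priors of the special coefficients one at a time, conditioning on all the other coefficients. In one step, $f=f_*+\xi\varphi$, where $f_*$ is a density, $\int\varphi=0$, and
\[
\lambda\equiv\int\varphi^2/f_*\le Ch^{2s+\ell}=C\log n/n .
\]
Let $M_j=\int x^j(\pi_+-\pi_-)\,dx$. By the Cauchy--Schwarz inequality with reference law $f_*^{\otimes n}$, the squared $L^1$ distance between the two mixtures is at most
\[
\iint(1+\lambda\xi\xi')^n\,(\pi_+-\pi_-)(\xi)\,(\pi_+-\pi_-)(\xi')\,d\xi\,d\xi'=\sum_j\binom nj\lambda^jM_j^2 .
\]
Since $M_j=0$ for $j\le k$ and $|M_j|\le2$, this is at most $4\sum_{j>k}(Ce\log n/j)^j\le n^{-4}$ for large $C_2$. There are fewer than $n$ steps.
\end{proof}

\begin{proof}[Proof of the lower bound in case (a)]
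Suppose that along a subsequence some estimators $\hat\upsilon$ had maximal risk $o(t_+-t_-)$. Consider the test that compares $\hat\upsilon-\upsilon^0$ with $(t_++t_-)/2$. It uses only the sample and the ordinary coefficients. By Lemmas \ref{lem:margin} and \ref{lem:sep}, both of its error probabilities would tend to zero. This contradicts Lemma \ref{lem:tv}. Hence
\[
R_n(\iota_1)\ge c(h^a/k)^{1+\alpha}\asymp(\log n/n)^{\beta_2}(\log n)^{-1-\alpha}.\qedhere
\]
\end{proof}

\app{Proofs of Theorem \ref{thm:clt} and Remark \ref{rem:L1}}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Here $a\alpha>1$, so $s>2$ and $\mu(b)\asymp b$. We also have $nb^{\ell+1}\to\infty$. By \eqref{eq:pilot} and $\beta_2>\beta_1$, $E\mathcal E=o(b)$.

Let $H(z')=\int\Psi(z)U_b(z-z')\,dz$. The proof of Lemma \ref{lem:lin} gives $|H|\le C/b$ and $EH(Z)^2\le C/b$. Also $EH(Z)=\int\Psi u_b=O(1)$.

Near the point in the hypothesis, $\{u=0\}$ is a $C^1$ hypersurface transversal to $p$. There $\partial_p\Psi$ is a bounded function plus a nonzero measure of one sign carried by the surface. Accordingly $H=H_1+H_2$ locally, where $H_1$ is bounded and $H_2$ is supported within distance $b$ of the surface, on a set of volume $O(b)$. The integral of $H_2$ against a fixed nonnegative bump centered at the point has a nonzero limit. By the Cauchy--Schwarz inequality, the local integral of $H_2^2$ is at least $c/b$. As $f\ge c$ near the point,
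\[
\sigma_n^2\equiv\Var H(Z)\asymp1/b .
\]

Next, $\tilde H-H$ has supremum at most $C/b$ and $L^1$ norm at most $C\mathcal E/b$. Therefore
\begin{equation}\label{eq:close}
E(\hat H_j-H(Z_j))^2\le C\,E\mathcal E/b^2+C/(nb^{\ell+2})=o(1/b).
\end{equation}
Given $\mathcal I_1$ and $\mathcal I_2$, the $\hat H_j$ are i.i.d.\ with mean $N^{-1}\sum_{i\in\mathcal I_2}\hat Y_{p,i}u_b(Z_i)$. By Lemma \ref{lem:lin} and \eqref{eq:pilot}, this mean equals
\[
\upsilon_P(p)+O_p(n^{-1/2}+b^s+n^{-\beta_2})=\upsilon_P(p)+o_p((nb)^{-1/2}).
\]
Together with \eqref{eq:close}, this gives
\[
\hat\upsilon_n-\upsilon_P(p)=\frac1N\sum_{j\in\mathcal I_3}\{H(Z_j)-EH(Z)\}+o_p((nb)^{-1/2}).
\]
Since $\|H\|_\infty^2/(N\sigma_n^2)\le C/(nb)\to0$, Lindeberg's theorem applies. The same bound shows that the sample variance of the $H(Z_j)$ is $\sigma_n^2(1+o_p(1))$. By \eqref{eq:close}, so is $\hat\sigma_n^2$.
\end{proof}

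\begin{proof}[Proof of Remark \ref{rem:L1}]
Take $h=(\log n/n)^{1/(2a+1)}$, $\alpha=0$ and $\omega=1$ on $[0,1]$.

For the upper bound, add independent noise to split the observation into independent copies with sample sizes $n/4$, $n/4$ and $2^{-j}n/4$ for $j\ge0$. Replace $U_b$ by a kernel of order $\lceil a\rceil$ at bandwidth $b$, one-sided near the endpoints. The first copy gives $\hat u$, with $\sup|\hat u-u|\le\epsilon=C_0h^a$ except with probability $1/n$. The second estimates $\int\hat\psi u$ and $\int u$ with error $O(n^{-1/2})$.

The remaining copies give independent estimates $\hat d_j\sim\mathcal N(d_j,\sigma_j^2)$ for which \eqref{eq:levels} holds with $\ell=1$. The functions $Q_j(\zeta)=\exp(\zeta\hat d_j-\zeta^2\sigma_j^2/2)$ satisfy \eqref{eq:moments}. The proof of Lemma \ref{lem:exp} therefore applies, with $\hat v=\sum_{j\le J}\hat d_j$.

As in Lemma \ref{lem:rough}, $\int_{\mathcal W}\hat G$ estimates $\int(u_+-\hat\psi u)$ with bias at most $C\epsilon/k$ and variance at most $Ch\epsilon^2e^{Ck}$. Now use $\int|u|=2\int u_+-\int u$, truncate the estimator to a bounded interval, and take $c_0$ small.

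For the lower bound, take $u=h^a\sum_i\xi_i\phi(z/h-i)$, where $\phi$ is a small smooth bump and the translates have disjoint supports in $[0,1]$. Let the $\xi_i$ be i.i.d.\ with density $\pi_\pm$ from Lemma \ref{lem:prior}, for $\alpha=0$ and $k=\lceil C_2\log n\rceil$. Then $\int|u|$ is a constant times $h^{a+1}\sum_i|\xi_i|$, and $E_+|\xi_i|-E_-|\xi_i|=4c_*/k$.

The two means of $\int|u|$ thus differ by at least $ch^a/k$, while its standard deviation is $O(h^{a+1/2})$. The proof of Lemma \ref{lem:tv} applies with $e^{n\lambda\xi\xi'}$ in place of $(1+\lambda\xi\xi')^n$, where $\lambda=h^{2a+1}\int\phi^2$. The testing argument for case (a) completes the proof.
\end{proof}

\end{document}
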